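# Carleson measure estimates for caloric functions without Ahlfors-David regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Omega\subset\mathbb R^{n+1}$ be an open set with corkscrew balls, each preceded in time by a piece of $\Omega^c$ of substantial thermal capacity. We prove that bounded caloric functions in $\Omega$ satisfy Carleson measure estimates if and only if $\partial\Omega$ is contained in a parabolic uniformly rectifiable set. Nothing is assumed about surface measure. In particular, an arbitrary Ahlfors-David regular set is parabolic uniformly rectifiable if and only if the estimates hold in its complement.

## 1. Introduction

Among Ahlfors-David regular (ADR) sets, uniform rectifiability is equivalent to a Carleson measure estimate for bounded harmonic functions [HMM, GMT]. Garnett [G] showed that, under corkscrew and capacity density conditions, regularity can be dropped: the estimate holds exactly when the boundary can be enlarged to a uniformly rectifiable one. This paper treats the corresponding question for the heat equation.

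Let $n\ge2$, let $\Omega\subset\mathbb R^{n+1}$ be open, and put $E=\partial\Omega$ and $\delta=\operatorname{dist}(\cdot,E)$. Balls and distances are parabolic. The estimate in question is

$$\iint_{\Omega\cap B(x,r)}|\nabla u|^2\,\delta\le C\|u\|_\infty^2\,r^{n+1},\qquad x\in E,\ r>0,\tag{1.1}$$

for all bounded solutions of $\partial_tu=\Delta u$ in $\Omega$. Bortz, Hoffman, Hofmann, Luna Garcia and Nyström [BHHLN] proved it when $E$ is parabolic uniformly rectifiable (P-UR). Our main result extends their theorem and shows that the extension is sharp.

**Theorem 1.2.** *Consider the following statements.*

*(a) $E$ is contained in a P-UR set.*

*(b) The estimate (1.1) holds.*

*(c) Every caloric function $u$ in $\Omega$ with $|u|\le1$ satisfies*

$$\iint_{\{y\in\Omega\cap B(x,r):\ \delta|\nabla u|>\varepsilon_0\}}\delta^{-1}\le Cr^{n+1},\qquad x\in E,\ r>0.\tag{1.3}$$

*Then (a) ⇒ (b) ⇒ (c) for every open set and every $\varepsilon_0>0$. If $\Omega$ has capacitary corkscrews with constant $c_0$ (Definition 2.4), then (c) ⇒ (a) for some $\varepsilon_0=\varepsilon_0(n,c_0)$. All implications are quantitative.*

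The hypothesis of the converse follows from the corkscrew condition together with either the time-backward capacity density condition, or a lower bound on the Hausdorff content of $E$ in some dimension greater than $n$ (Lemma 2.5). For regular sets this gives an exact converse to [BHHLN, Theorem 1.1].

**Theorem 1.4.** *An ADR set $E$ is P-UR if and only if (1.1) holds in $\Omega=\mathbb R^{n+1}\setminus E$. The same equivalence holds in every open set $\Omega$ with ADR boundary $E$ that satisfies the corkscrew condition.*

The closest earlier result is due to Bortz, Hidalgo-Palencia, Hofmann and Warta [BHHW]. They prove that (1.1) implies that $E$ is P-UR under three assumptions: $\Omega$ has corkscrews, $E$ is ADR, and the capacity density condition holds both forward and backward in time. Theorem 1.4 removes the third assumption, which fails, for instance, in the complement of a half-hyperplane $\{x_n=0,\ t\ge0\}$ or of any bounded set. Theorem 1.2 also removes the second, and weakens (1.1) to (1.3). The work [BHHW] builds on the results of Bortz, Hofmann, Martell and Nyström [BHMN1, BHMN2] on the $L^p$ Dirichlet problem. We do not use the theorems of these three papers, and in Section 6 we remove time symmetry from that problem as well.

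We now describe the method and its sources. The implication (a) ⇒ (b) follows quickly from [BHHLN] by Garnett's argument. For the converse we first obtain a corona decomposition for caloric measure, following the scheme of [GMT] and [G]. In each stopping time regime we prove a square function estimate for the Green function by integration by parts, as in [HLMN, BHMN1, BFHH]. From there our route differs from that of [BHMN2, BHHW], in that no approximating graphs are built.

By compactness (compare [DM]), at most scales the Green function is close to a sum of at most two half-space solutions. The main new step is to exclude two distinct boundary planes. To do so we construct signed measures that are odd in the gradient of the Green function, and show that they are usually almost proportional to caloric measure. Flatness alone does not imply parabolic uniform rectifiability [BP, Observation 4.19], so we finish by bounding the $\beta$ numbers directly by the square function. This step is in the spirit of Dorronsoro [Dor] and of Azzam's work [A] on the elliptic Green function. A further ingredient, Lemma 2.9, bounds the Green function without any continuity at the boundary.

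Section 2 fixes notation. Section 3 contains the corona decomposition, and Section 4 the analysis in a single regime. The theorems are proved in Section 5, and Section 6 contains some complements. Two technical lemmas are proved in the appendix.

## 2. Preliminaries

Points of $\mathbb R\times\mathbb R^n$ are written $x=(t_x,X)$, $y=(t_y,Y)$, and so on. All metric notions refer to $\|x-y\|=\max(|t_x-t_y|^{1/2},|X-Y|)$. This metric is equivalent to that of [BHHLN], and its balls are convex. The operators $\nabla$, $\operatorname{div}$ and $\Delta$ act in space. A *plane* is a set $\{y:\nu\cdot Y=a\}$ with $|\nu|=1$. The heat kernel is $\Gamma$, so that $\Gamma(x)\lesssim\|x\|^{-n}$. We write $\hat y$ for a point of $E$ nearest to $y$. In proving the converse we may assume that $E$ has more than one point.

**Definition 2.1** ([HLN, BHHLN]). A closed set $F$ is *ADR* if $\sigma=\mathcal H^{n+1}|_F$ satisfies $\sigma(B(y,r))\approx r^{n+1}$ for $y\in F$ and $0<r<\operatorname{diam}F$. It is *P-UR* if, in addition, for the same $y$ and $r$,

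$$\int_0^r\!\!\int_{B(y,r)}\beta_F(z,s)^2\,\frac{d\sigma(z)\,ds}{s}\lesssim r^{n+1},\qquad \beta_F(z,s)^2=\inf_{P}\frac1{s^{n+3}}\int_{B(z,s)}\operatorname{dist}(\cdot,P)^2\,d\sigma.\tag{2.2}$$

The infimum is over all planes.

**Theorem 2.3** ([BHHLN, Theorem 1.1]). *If $F$ is P-UR, then (1.1) holds in $\mathbb R^{n+1}\setminus F$, with $C$ depending only on $n$ and the P-UR constants.*

**Definition 2.4.** The set $\Omega$ has *capacitary corkscrews* with constant $c_0\in(0,1)$ if, for all $x\in E$ and $0<r<\operatorname{diam}E$, there are a point $p$ and a positive measure $\mu$ such that

- $B(p,c_0r)\subset\Omega\cap B(x,r)$;
- $\operatorname{supp}\mu\subset(B(x,r)\setminus\Omega)\cap\{t\le t_p-(c_0r)^2\}$;
- $\Gamma*\mu\le1$, and $\mu$ has total mass $c_0r^n$.

The first requirement by itself is the *corkscrew condition*. It implies that $E$ has Lebesgue measure zero.

**Lemma 2.5.** *A set $\Omega$ satisfying the corkscrew condition has capacitary corkscrews if one of the following holds for all $x\in E$ and $0<r<\operatorname{diam}E$, with fixed $a,c>0$ and $s>n$.*

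*(i) The set $(\overline B(x,r)\setminus\Omega)\cap\{t\le t_x-(ar)^2\}$ has thermal capacity at least $cr^n$.*

*(ii) $\mathcal H^s_\infty(E\cap B(x,r))\ge cr^s$.*

*In particular this is so if $E$ is ADR.*

*Proof.* In case (i), use the capacity bound at scale $r/2$ and a corkscrew ball in $B(x,ar/4)$.

In case (ii), Frostman's lemma gives a measure $m$ on $E\cap\overline B(x,r/2)$ of mass $\gtrsim r^s$, with $m(B(y,\rho))\le\rho^s$ for all balls. Hence $\Gamma*m\lesssim r^{s-n}$. Let $x'\in\operatorname{supp}m$ have the largest time coordinate. The part of $B(x,r)$ where $t_{x'}-2(\eta r)^2<t\le t_{x'}$ is covered by $C\eta^{-n}$ balls of radius $\eta r$, so its mass is at most $C\eta^{s-n}r^s$. For small $\eta$, half of the mass therefore lies in $\{t\le t_{x'}-2(\eta r)^2\}$. Take for $\mu$ a multiple of that part of $m$, and take a corkscrew ball in $B(x',\eta r)$. ∎

**Lemma 2.6** ([HK, Theorem 2.2]). *There are nested Borel partitions $\mathbb D_k$, $k\in\mathbb Z$, of $E$ such that each $Q\in\mathbb D_k$ has a center $x_Q\in E$ with*
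$$E\cap B(x_Q,\ell(Q)/3)\subset Q\subset B(x_Q,2\ell(Q)),\qquad \ell(Q):=16^{-k}.$$

No measure on $E$ is needed for this. Cubes carry their generation as a label, and inclusion between cubes means descent. We put $\mathbb D=\bigcup_k\mathbb D_k$ and $B_Q=B(x_Q,3\ell(Q))$. Dilates of the balls $B_Q$ of one generation by a fixed factor have bounded overlap.

We use the probabilistic description of caloric measure [Doob]. Let $\mathcal X_s$ be the process started at $p\in\Omega$ whose time coordinate is $t_p-s$ and whose space coordinate is Brownian motion with generator $\Delta$. Let $\tau$ be its exit time from $\Omega$. Caloric measure $\omega^p$ is the law of $\mathcal X_\tau$ on $\{\tau<\infty\}$. The Green function $G^p\ge0$ is the density of the occupation measure before time $\tau$, and we set $G^p=0$ off $\Omega$. By the strong Markov property,

$$G^p(y)=\Gamma(p-y)-\int\Gamma(z-y)\,d\omega^p(z)\tag{2.7}$$

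in $\Omega$, and almost everywhere in $\mathbb R^{n+1}$. Thus $(\partial_t+\Delta)G^p=\omega^p$ away from $p$, as distributions.

Let $\mu$ be as in Definition 2.4 and let $v=\Gamma*\mu$. Since $v$ is bounded and caloric in $\Omega$, the limit $v_\tau=\lim_{s\uparrow\tau}v(\mathcal X_s)$ exists almost surely and has expectation $v(p)$. It vanishes if $\tau=\infty$. For Borel $A\subset E$ put $v_A(p)=\mathbb E_p[v_\tau;\,\tau<\infty,\ \mathcal X_\tau\in A]$. By the strong Markov property $v_A$ is caloric in $\Omega$. It is additive in $A$, and

$$v_E=v,\qquad 0\le v_A(p)\le\omega^p(A),\qquad v_A(p)=\int_Av\,d\omega^p\ \text{ if }A\cap\operatorname{supp}\mu=\emptyset.\tag{2.8}$$

From here through Section 4, $\Omega$ has capacitary corkscrews.

**Lemma 2.9.** *Let $x\in E$, $0<r<\operatorname{diam}E$, $M\ge8$ and $p\in\Omega\setminus B(x,2Mr)$. Then, with $C=C(n,c_0)$,*
$$\sup_{B(x,r)}G^p\le CM^{-2}\sup_{B(x,Mr)}G^p+Cr^{-n}\omega^p(B(x,Mr)).$$

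*Proof.* Put $B'=B(x,Mr)$ and
$$w(y)=\Gamma(p-y)-\int_{E\setminus B'}\Gamma(z-y)\,d\omega^p(z).$$
This is a smooth solution of the adjoint equation in all of $B'$. By (2.7), $w\ge G^p\ge0$ there, and the mean of $w$ over $B'$ is at most $CH$, where $H=\sup_{B'}G^p+(Mr)^{-n}\omega^p(B')$. Interior estimates give
$$|\nabla^2w|+|\partial_tw|\le CH(Mr)^{-2}\quad\text{in }B(x,Mr/2).$$

Take $\mu$ from Definition 2.4 for $B(x,r)$. By (2.8),
$$\int w\,d\mu=v(p)-v_{E\setminus B'}(p)=v_{E\cap B'}(p)\le\omega^p(B').$$
So some $y_0=(t_0,Y_0)\in B(x,r)$ has $w(y_0)\le c_0^{-1}r^{-n}\omega^p(B')$. For $(t,Y)\in B(x,r)$, Taylor's formula gives
$$w(t_0,Y)+w(t_0,2Y_0-Y)\le2w(y_0)+CHM^{-2}.$$
The second term on the left is nonnegative, and $|w(t,Y)-w(t_0,Y)|\le CHM^{-2}$. The lemma follows. ∎

## 3. A corona decomposition for caloric measure

We begin with caloric functions that oscillate at a prescribed place. Potentials are used for the same purpose in [G, Lemma 3.3].

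**Lemma 3.1.** *There are $\kappa,\varepsilon_0,\varepsilon_1\in(0,1)$, depending only on $n$ and $c_0$, with the following property. For each cube $Q$ with $\ell(Q)<\operatorname{diam}E$ there are points $p_Q,q_Q\in\Omega\cap B(x_Q,\ell(Q))$, at distance at least $\kappa\ell(Q)$ from $E$, such that $\omega^{p_Q}(Q)\ge2\varepsilon_1$. Moreover, if $A\subset Q$ is Borel and $\omega^{p_Q}(Q\setminus A)\le\varepsilon_1$, then there is a caloric function $u$ in $\Omega$ with*
$$0\le u(p)\le\omega^p(A)\ \text{ for all }p\in\Omega,\qquad\delta(q_Q)|\nabla u(q_Q)|\ge2\varepsilon_0.$$

*Proof.* Apply Definition 2.4 to $B(x_Q,r)$, where $r=\ell(Q)/M$ and $M\ge6$ will be chosen. We obtain $p_Q$, $\mu$ and $v=\Gamma*\mu$. Translate and dilate so that $p_Q=0$ and $r=1$. Then $\mu$ belongs to the weakly compact set of measures of mass $c_0$ on $\overline B(0,2)\cap\{t\le-c_0^2\}$.

For any such measure, $v(-c_0^2/4,\cdot)$ is positive, real analytic, and tends to zero at infinity. Its gradient therefore does not vanish identically on $\{|Y|\le c_0/2\}$. By compactness there is a point $q_Q=(-c_0^2/4,Y)$ with $|Y|\le c_0/2$ and $|\nabla v(q_Q)|\ge c$. Also $v(0)\ge c$. Here $c=c(n,c_0)$ is independent of $M$.

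On $E\setminus Q$ we have $v\le CM^{-n}$. Let $u=v_A$. Then $v-u=v_{Q\setminus A}+v_{E\setminus Q}$ is nonnegative and caloric in $B(0,c_0)$, and is at most $\varepsilon_1+CM^{-n}$ at the origin. Since $q_Q$ is earlier than the origin, Harnack's inequality and interior estimates give
$$|\nabla(v-u)(q_Q)|\le C(\varepsilon_1+M^{-n}).$$
Also $\omega^{p_Q}(Q)\ge v_Q(0)\ge c-CM^{-n}$. Choose $M$ large and $\varepsilon_1$ small. Since $\delta(q_Q)\ge c_0/2$, the lemma follows. ∎

The next condition is the analogue of the one in [G, Theorem 1.2].

**Definition 3.2.** We say that $\Omega$ has the *packing property* if there is $C_1$ such that
$$\sum_{Q\in\mathcal F}\ell(Q)^{n+1}\le C_1\ell(Q_0)^{n+1}$$
whenever $\mathcal F$ is a family of subcubes of a cube $Q_0$ with $\ell(Q_0)<\operatorname{diam}E$, and there are pairwise disjoint Borel sets $A_Q\subset Q$, $Q\in\mathcal F$, with $\omega^{p_Q}(Q\setminus A_Q)\le\varepsilon_1$.

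**Lemma 3.3.** *If (1.3) holds with the $\varepsilon_0$ of Lemma 3.1, then $\Omega$ has the packing property.*

*Proof.* We use random signs, as in [GMT]. We may assume that $\mathcal F$ is finite. Let $u_Q$ be the function associated with $A_Q$, and let $u=\sum\pm u_Q$ with independent uniform signs. Since the $A_Q$ are disjoint, $|u|\le1$.

For vectors $a,b$ we have $\max|b\pm a|\ge|a|$. Hence, for each $Q$, we have $\delta(q_Q)|\nabla u(q_Q)|\ge2\varepsilon_0$ with probability at least $1/2$. In that event, interior estimates give $\delta|\nabla u|>\varepsilon_0$ on a ball $B(q_Q,\kappa'\ell(Q))$, where $\kappa'=\kappa'(n,c_0)<\kappa/2$. On this ball $\delta\approx\ell(Q)$. These balls therefore have bounded overlap, and they lie in $B(x_{Q_0},4\ell(Q_0))$. Take expectations in (1.3). ∎

For the rest of this section and in Section 4 we assume the packing property. Implicit constants depend on $n$, $c_0$ and $C_1$. Taking $A_Q=Q$, we obtain a substitute for upper regularity:

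$$\sum_{Q\in\mathcal F}\ell(Q)^{n+1}\lesssim r^{n+1}\quad\text{if the cubes of }\mathcal F\text{ are disjoint, have }\ell(Q)\le r,\text{ and meet }B(y,r).\tag{3.4}$$

Cubes with $\ell(Q)\ge\operatorname{diam}E$ cause no difficulty here, since each generation has a bounded number of them.

The next lemma produces the set that will be shown to be P-UR. As in [G], it is obtained by adding pieces away from $E$. The proof is in the appendix.

**Lemma 3.5.** *There is a measure $\sigma$ with support $F\supset E$ such that $\sigma(B(y,r))\approx r^{n+1}$ for all $y\in F$ and $r>0$. Moreover, there is $c_2>0$ such that $F\cap B(y,c_2\delta(y))$ lies in a plane for every $y\in F\setminus E$.*

In particular $F$ is ADR and $\sigma\approx\mathcal H^{n+1}|_F$.

For a cube $R$ with $\ell(R)<\operatorname{diam}E$, put $\omega_R=\ell(R)^{n+1}\omega^{p_R}$. Given $\lambda,\Lambda>0$, let $\operatorname{Stop}(R)$ consist of the maximal cubes $Q\subsetneq R$ for which
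$$\omega_R(Q)<\lambda\ell(Q)^{n+1}\qquad\text{or}\qquad\omega_R\big(B(x_Q,4\ell(Q))\big)>\Lambda\ell(Q)^{n+1}.$$
Call such a cube *low* if the first inequality holds, and *high* otherwise. The regime $\mathbf S(R)$ consists of the subcubes of $R$ not contained in any cube of $\operatorname{Stop}(R)$.

Given $Q_0$ with $\ell(Q_0)<\operatorname{diam}E$, let $\operatorname{Top}$ be the smallest family that contains $Q_0$ and contains $\operatorname{Stop}(R)$ whenever it contains $R$. The regimes $\mathbf S(R)$, $R\in\operatorname{Top}$, partition the subcubes of $Q_0$.

**Lemma 3.6.** *One can fix $\lambda$ and $\Lambda$, depending only on $n$, $c_0$ and $C_1$, so that $\sum_{R\in\operatorname{Top}}\ell(R)^{n+1}\lesssim\ell(Q_0)^{n+1}$.*

*Proof.* For $R\in\operatorname{Top}$, let $A_R$ be $R$ with its low stopping cubes removed. By (3.4), $\omega^{p_R}(R\setminus A_R)\le C\lambda\le\varepsilon_1$ if $\lambda$ is small. Let $\mathcal L(R)$ consist of $R$ and all cubes reached from $R$ by repeatedly passing to a low stopping cube. The sets $A_Q$, $Q\in\mathcal L(R)$, are disjoint. Hence
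$$\sum_{Q\in\mathcal L(R)}\ell(Q)^{n+1}\le C_1\ell(R)^{n+1}.$$

Next take finitely many high cubes in $\operatorname{Stop}(R)$. Select among them, greedily by size, cubes $Q_j$ for which the balls $B(x_{Q_j},4\ell(Q_j))$ are disjoint. Each of the original cubes meets some $B(x_{Q_j},8\ell(Q_j))$ and is no larger than that $Q_j$. By (3.4),
$$\sum_{Q\in\operatorname{Stop}(R)\text{ high}}\ell(Q)^{n+1}\le C\Lambda^{-1}\ell(R)^{n+1}.$$

Every cube of $\operatorname{Top}$ belongs to some $\mathcal L(R)$ where $R$ is $Q_0$ or a high stopping cube. Let $\Sigma<\infty$ be the sum in the lemma, restricted to $\ell(R)\ge\epsilon$. Then $\Sigma\le C_1\ell(Q_0)^{n+1}+CC_1\Lambda^{-1}\Sigma$. Choose $\Lambda$ large and let $\epsilon\to0$. ∎

## 4. Flatness in stopping time regimes

Fix $R$ with $\ell(R)<\operatorname{diam}E$, and fix $0<\epsilon<\ell(R)$. Put
$$\mathbf S=\{Q\in\mathbf S(R):\ell(Q)\ge\epsilon\},\qquad\omega=\omega_R,\qquad G=\ell(R)^{n+1}G^{p_R},\qquad r_0=\kappa\ell(R)/32.$$
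No constant below depends on $\epsilon$. As in [DS, BHHLN], we use the stopping time distance
$$d(y)=\min_{Q\in\mathbf S}\big(\|y-x_Q\|+\ell(Q)\big).$$
It is 1-Lipschitz, and $d\ge\max(\delta,\epsilon)$.

**Lemma 4.1.** *If $d(y)\le r\le r_0$, then*
$$\omega(B(y,r))\lesssim r^{n+1},\qquad\omega(B(y,65r))\ge\lambda r^{n+1},\qquad\sup_{B(y,r)}G\lesssim r.$$

*Proof.* Choose $Q\in\mathbf S$ with $\|y-x_Q\|+\ell(Q)\le r$. Its ancestor $Q'$ with $r\le\ell(Q')<16r$ belongs to $\mathbf S\setminus\{R\}$. We have $B(y,r)\subset B(x_{Q'},4\ell(Q'))$ and $Q'\subset B(y,65r)$. This proves the first two bounds.

Let $\Theta(s)=s^{-1}\sup_{B(x_Q,s)}G$. Since $d(x_Q)\le r$, the first bound and Lemma 2.9, with $M$ a large constant, give
$$\Theta(s)\le\tfrac12\Theta(Ms)+C\qquad(r\le s\le r_0/M).$$
For $r_0/M<s\le2r_0$ we have $\Theta(s)\lesssim1$, because $\delta(p_R)\ge32r_0$ and $G\le\ell(R)^{n+1}\Gamma(p_R-\cdot)$. Iteration gives $\Theta(2r)\lesssim1$. ∎

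Take a smooth Whitney partition of unity of $E^c$, subordinate to boundedly overlapping balls $B(y_j,\delta(y_j)/100)$. Let $\Psi$ be the sum of those members whose support meets
$$\mathcal O=\{d\le2\delta,\ d\le r_0/2\}.$$
Then $\Psi\in C_c^\infty(E^c)$, $0\le\Psi\le1$, and $\Psi=1$ on $\mathcal O$. On $\operatorname{supp}\Psi$ we have $d\le3\delta$ and $d\le r_0$. In particular $\operatorname{supp}\Psi\subset B_R$. Lemma 4.1 and interior estimates give

$$G\lesssim\delta,\qquad|\nabla G|\lesssim1,\qquad|\nabla^2G|+|\partial_tG|\lesssim\delta^{-1}\qquad\text{on }\operatorname{supp}\Psi.\tag{4.2}$$

Also $|\nabla\Psi|+\delta|\partial_t\Psi|\lesssim\delta^{-1}1_{\mathcal T}$, where $\mathcal T=\operatorname{supp}\Psi\setminus\mathcal O$. We claim that

$$\iint_{\mathcal T\cap B(x,r)}\delta^{-1}\lesssim r^{n+1},\qquad x\in E,\ r>0.\tag{4.3}$$

The part of $\mathcal T$ where $d>r_0/2$ lies in $B_R$ and has $\delta\approx r_0$. It meets $B(x,r)$ only if $r\gtrsim r_0$, so its contribution is acceptable.

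For the remaining part, let $\mathcal J$ be the family of maximal cubes $J$ with $10\ell(J)\le\inf_Jd$. These cubes partition $E$, and $d\approx\ell(J)$ on $J$. If $2\delta(y)<d(y)\le3\delta(y)$, then $d(\hat y)\approx\delta(y)$. So the cube $J\ni\hat y$ has $\ell(J)\approx\delta(y)$, and the points $y$ attached to $J$ contribute at most $C\ell(J)^{n+1}$. Now (4.3) follows from (3.4).

The following identity supplies both the square function estimate and the signed measures mentioned in the introduction. For $V=(V_0,V')$ we write $\operatorname{Div}V=\partial_tV_0+\operatorname{div}V'$.

**Lemma 4.4.** *Let $G_t+\Delta G=0$ in an open set, and let $\Phi$ be a homogeneous polynomial on $\mathbb R^n$ of degree $k\ne1$. Evaluate $\Phi$, its gradient $\Phi'=(\Phi_i)$ and its Hessian $(\Phi_{ij})$ at $\nabla G$, and put*
$$V^\Phi=\Big(-\tfrac{k+1}{k-1}\,G\Phi,\ \ \Phi\nabla G-G\nabla[\Phi(\nabla G)]+\tfrac2{k-1}\,GG_t\Phi'\Big).$$
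*Then, summing over repeated indices,*
$$\operatorname{Div}V^\Phi=-G\,\Phi_{ij}G_{il}G_{jl}+\tfrac2{k-1}\,GG_t\,\Phi_{ij}G_{ij}.$$

*Proof.* We have $(\partial_t+\Delta)[\Phi(\nabla G)]=\Phi_{ij}G_{il}G_{jl}$, and $\xi\cdot\Phi'(\xi)=k\Phi(\xi)$ by Euler's identity. Therefore
$$\operatorname{div}\big(\Phi\nabla G-G\nabla[\Phi(\nabla G)]\big)=\partial_t(G\Phi)-2\Phi G_t-G\,\Phi_{ij}G_{il}G_{jl},$$
$$\operatorname{div}(GG_t\Phi')=\partial_t(G\Phi)+(k-1)\Phi G_t+GG_t\,\Phi_{ij}G_{ij}.$$
Add $2/(k-1)$ times the second line to the first. ∎

Put $D=G(|\nabla^2G|^2+G_t^2)$. Define smooth, compactly supported signed measures
$$\varrho_0=\operatorname{Div}(\Psi V^{1})\,dy,\qquad\varrho_i=\operatorname{Div}(\Psi V^{\xi_i^3})\,dy\quad(1\le i\le n),$$
and let $\varrho=\sum_{i=0}^n|\varrho_i|$. Note that $V^1=(G,\nabla G)$.

**Lemma 4.5.** *For every ball of radius $r$, $\ \iint_B\Psi D+\varrho(B)\lesssim r^{n+1}$.*

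*Proof.* By (4.2), the fields under consideration satisfy $|V'|\lesssim1$, $|V_0|\lesssim\delta$ and $|\operatorname{Div}V|\lesssim D\lesssim\delta^{-1}$ on $\operatorname{supp}\Psi$. So the density of $\varrho$ is at most $C(\Psi D+\delta^{-1}1_{\mathcal T})\lesssim\delta^{-1}$. This settles balls $B(y,r)$ with $r\le\delta(y)/2$. Any other ball lies in $B(\hat y,3r)$. In view of (4.3), it remains to estimate $\iint_{B(x,r)}\Psi D$ for $x\in E$.

For $\Phi=|\xi|^2$, Lemma 4.4 gives $\operatorname{Div}V^\Phi=-2G(|\nabla^2G|^2+2G_t^2)\le-2D$. Let $\phi$ be a standard cutoff equal to 1 on $B(x,r)$ and supported in $B(x,2r)$. Then
$$2\iint\Psi\phi D\le\iint V^\Phi\cdot\nabla_{t,X}(\Psi\phi)\lesssim\iint_{\mathcal T\cap B(x,2r)}\delta^{-1}+\iint_{B(x,2r)}r^{-1}\lesssim r^{n+1}.\qquad∎$$

Let $N\ge1000$ be a parameter. For a cube $Q$ with $\ell=\ell(Q)$, define
$$U_Q=\{y\in B(x_Q,N\ell):\delta(y)>\ell/N\},\qquad b(Q)^2=\ell^{-n-1}\iint_{U_Q}\Psi D,$$
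$$\alpha(Q)=\max_{0\le i\le n}\ \inf_{|c|\le1}\ \sup_\phi\ \ell^{-n-1}\Big|\int\phi\,d(\varrho_i-c\varrho)\Big|.$$
The supremum is over functions supported in $B(x_Q,N\ell)$ with Lipschitz constant at most $1/\ell$. These coefficients resemble Tolsa's $\alpha$ numbers [T]. The next lemma is a standard almost orthogonality estimate, proved in the appendix.

**Lemma 4.6.** $\sum_{Q\in\mathbb D}\alpha(Q)^2\ell(Q)^{n+1}\lesssim_N\ell(R)^{n+1}$.

Let $\mathbf S^*=\{Q\in\mathbb D:d(x_Q)\le\ell(Q)\le\ell(R)\}$. This is a finite family containing $\mathbf S$.

**Definition 4.7.** A cube $Q\in\mathbf S^*$ is *good* if

1. $N^2\ell(Q)\le r_0$;
2. $d\le\ell(Q)/N$ on $E\cap B(x_Q,2N\ell(Q))$;
3. $b(Q)\le1/N$ and $\alpha(Q)\le1/N$.

Put $\gamma(Q)=b(Q)$ if $Q$ is good, and $\gamma(Q)=1$ for the other cubes of $\mathbf S^*$.

If $Q$ is good, then $d\le\delta+\ell(Q)/N\le r_0/2$ on $B(x_Q,N\ell(Q))$. Hence $U_Q\subset\mathcal O$, and $G\lesssim\delta+\ell(Q)/N$ on that ball.

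**Lemma 4.8.** $\sum_{Q\in\mathbf S^*}\gamma(Q)^2\ell(Q)^{n+1}\lesssim_N\ell(R)^{n+1}$.

*Proof.* The sets $U_Q$ have bounded overlap, depending on $N$. Lemma 4.5 thus gives $\sum b(Q)^2\ell(Q)^{n+1}\lesssim_N\ell(R)^{n+1}$. Together with Lemma 4.6 and Chebyshev's inequality, this handles the good cubes and those that fail (3).

Only $O_N(1)$ cubes of $\mathbf S^*$ fail (1). If $Q\in\mathbf S^*$ fails (2), some $z\in E\cap B(x_Q,2N\ell(Q))$ has $\ell(Q)/N<d(z)\le(2N+1)\ell(Q)$. The cube $J\in\mathcal J$ containing $z$ then has $\ell(J)\approx_N\ell(Q)$. Each $J$ arises from $O_N(1)$ cubes $Q$, and (3.4) applies to these $J$. ∎

**Lemma 4.9.** *There is $c_1=c_1(n,\lambda)>0$ with the following property. For every $\eta>0$ there is $N=N(\eta,n,c_0,C_1)$ such that each good cube $Q$ has a unit vector $\nu_Q$ and numbers $a_\pm\ge0$, with $a_++a_-\ge c_1$, for which the function $h(y)=\nu_Q\cdot(Y-X_Q)$ satisfies*
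$$\big|\delta-|h|\big|\le\eta\ell(Q),\qquad|G-a_+h_+-a_-h_-|\le\eta\ell(Q)\qquad\text{on }B(x_Q,50\ell(Q)).$$

*Proof.* Let $m_P$ denote Lebesgue measure on a plane $P$. Put $c_1=\lambda/m_P(\overline B(0,65))$, where $P$ is any plane through the origin.

Suppose that the lemma fails for some $\eta$. Then there are counterexamples $Q_j$ with $N_j\to\infty$, possibly in different open sets with the same constants. Translate and dilate so that $x_{Q_j}=0$ and $\ell(Q_j)=1$. In doing so, divide $G$ by $\ell(Q_j)$ and the measures by $\ell(Q_j)^{n+1}$. The poles tend to infinity. We pass to subsequences without comment.

*Step 1: the limit of the Green functions.* The functions $\delta_j$ converge locally uniformly to $\operatorname{dist}(\cdot,E_\infty)$, for a closed set $E_\infty\ni0$. We have $0\le G_j\lesssim\delta_j+1/N_j$ on $B(0,N_j)$. Hence $G_j$ converges, locally uniformly everywhere and smoothly off $E_\infty$, to a continuous function $g\ge0$ that vanishes on $E_\infty$.

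Since $b(Q_j)\to0$, we have $\nabla^2g=0$ and $g_t=0$ on $\{g>0\}$. On a component $U$ of this set, $g$ therefore equals an affine function $L$ of the space variable alone, and $L=0$ on $\partial U$. Thus $U$ is open and closed in $\{L>0\}$, and so equals it. Since $g(0)=0$, the function $L$ is not constant.

Two disjoint half-spaces have opposite normals. Consequently $g=\sum_k(L_k)_+$ with at most two terms, and if there are two, then $\nabla L_1$ and $\nabla L_2$ point in opposite directions. Put $P_k=\{L_k=0\}$.

*Step 2: the limit of the boundaries.* The measures $\omega_j=(\partial_t+\Delta)G_j$ converge weakly to
$$\omega_\infty=\Delta g=\sum_k|\nabla L_k|\,m_{P_k},$$
and this measure is supported in $E_\infty$. By Definition 4.7(2) and Lemma 4.1, $\omega_\infty(\overline B(z,65r))\ge\lambda r^{n+1}$ for all $z\in E_\infty$ and $r>0$. Therefore $g\not\equiv0$ and $E_\infty=\bigcup_kP_k$.

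*Step 3: the planes coincide.* Let $\Phi$ be $1$ or $\xi_i^3$. The fields $\Psi_jV_j^\Phi$ are locally uniformly bounded. Off the null set $E_\infty$ they converge to the field $V^\Phi$ of $g$. On $\{L_k>0\}$ that field has spatial part $\Phi(\nabla L_k)\nabla L_k$ and a time component independent of $t$. It vanishes outside the closures of these half-spaces. Taking divergences, we get
$$\varrho_{0,j}\rightharpoonup\omega_\infty,\qquad\varrho_{i,j}\rightharpoonup\varrho_{i,\infty}:=\sum_k(\partial_iL_k)^3\,|\nabla L_k|\,m_{P_k}\quad(1\le i\le n).$$

By Lemma 4.5 the positive measures $\varrho$ of the $j$-th example also converge weakly. Since $\alpha(Q_j)\to0$, each of $\omega_\infty,\varrho_{1,\infty},\dots,\varrho_{n,\infty}$ is a constant multiple of that limit. As $\omega_\infty\ne0$, each $\varrho_{i,\infty}$ is a constant multiple of $\omega_\infty$.

If there were two distinct planes, it would follow that $(\partial_iL_1)^3=(\partial_iL_2)^3$ for every $i$. Then $\nabla L_1=\nabla L_2$, contrary to Step 1.

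So $E_\infty$ is a single plane $\{\nu\cdot Y=0\}$, and $g=a_+(\nu\cdot Y)_++a_-(\nu\cdot Y)_-$. Step 2 with $z=0$ and $r=1$ gives $a_++a_-\ge c_1$. Thus $Q_j$ satisfies the conclusion for large $j$, a contradiction. ∎

We now turn flatness into a square-summable estimate. With $\sigma$ and $F$ from Lemma 3.5, let
$$\widetilde\beta(Q)=\inf_P\ \ell(Q)^{-2}\int_{B_Q}\operatorname{dist}(z,P)^2\,d\sigma(z).$$
We always have $\widetilde\beta(Q)\lesssim\ell(Q)^{n+1}$.

**Proposition 4.10.** $\sum_{Q\in\mathbf S(R)}\widetilde\beta(Q)\lesssim\ell(R)^{n+1}$.

*Proof.* It suffices to bound the sum over $\mathbf S$ uniformly in $\epsilon$. Fix $\eta<1/400$, small in terms of $n$ and $c_1$, and then fix $N$ as in Lemma 4.9. By Lemma 4.8, only good cubes need to be considered.

Let $\chi:\mathbb R^n\to[0,1]$ be smooth, with $\chi(\xi)=0$ for $|\xi|\le c_1/4$ and $\chi(\xi)=1$ for $|\xi|\ge c_1/3$. Consider the weighted Taylor polynomials
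$$L_y(z)=\chi(\nabla G(y))\,\big[G(y)+\nabla G(y)\cdot(Z-Y)\big].$$
For a good cube $Q$, with $\ell=\ell(Q)$ and $h$ as in Lemma 4.9, define convex sets
$$W_Q^\pm=\{y\in B(x_Q,10\ell):\pm h>\ell/100\},\qquad\widetilde W_Q^\pm=\{y\in B(x_Q,50\ell):\pm h>\ell/200\}.$$
By Lemma 4.9, $\widetilde W_Q^\pm\subset U_Q$. The same lemma and interior estimates give $|\nabla G\mp a_\pm\nu_Q|\le C\eta$ on $W_Q^\pm$.

**Claim 4.11.** *If $Q$ is good, $z\in B_Q$, and $y,y'$ both lie in $W_Q^+$ or both lie in $W_Q^-$, then*
$$|L_y(z)|\lesssim\ell(Q),\qquad|L_y(z)-L_{y'}(z)|\lesssim b(Q)\ell(Q).$$

The first bound follows from (4.2). For the second, consider $W_Q^+$; the other side is identical. If $a_+\le c_1/5$, then $\chi(\nabla G)=0$ throughout $W_Q^+$, and both terms vanish. If $a_+>c_1/5$, then $G\gtrsim\ell$ on $\widetilde W_Q^+$, and so
$$\iint_{\widetilde W_Q^+}\big(|\nabla^2G|^2+G_t^2\big)\lesssim b(Q)^2\ell^n.$$
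The functions $\nabla^2G$ and $G_t$ solve the adjoint equation. Hence $|\nabla^2G|+|G_t|+\ell|\nabla G_t|\lesssim b(Q)/\ell$ on $W_Q^+$. It follows that $|\nabla_YL_y(z)|+\ell|\partial_{t_y}L_y(z)|\lesssim b(Q)$ there. Integrating along the segment from $y$ to $y'$ proves the claim.

Now fix a good cube $Q\in\mathbf S$. Choose a sign for which $a_\pm\ge c_1/2$, and put $y_0=x_Q\pm(0,\ell(Q)\nu_Q)\in W_Q^\pm$. Then $|\nabla G(y_0)|\ge c_1/3$. So $P_Q=\{L_{y_0}=0\}$ is a plane, and $\operatorname{dist}(z,P_Q)\lesssim|L_{y_0}(z)|$.

Let $z\in B_Q$. Put $\ell_k=16^{-k}\ell(Q)$ and $Q^0=Q$. For $k\ge1$, let $Q^k$ be the cube of size $\ell_k$ containing $\hat z$. Let $m\ge1$ be the first index for which $Q^m$ is not good or $\ell_m<\delta(z)$. It exists because $\mathbf S^*$ is finite. We record three facts.

- For every $k$, $\hat z\in B(x_{Q^k},6\ell_k)$.
- We have $z\in B_{Q^k}$ for $k<m$, and also for $k=m$ unless $\ell_m<\delta(z)$.
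- We have $Q^m\in\mathbf S^*$, by Definition 4.7(2) for $Q^{m-1}$.

We construct points $y_1,\dots,y_m$ such that, for each $k<m$, the points $y_k$ and $y_{k+1}$ lie in the same one of the sets $W^\pm_{Q^k}$. Given $y_k\in W^\pm_{Q^k}$, put
$$y_{k+1}=\hat z\pm(0,\ell_{k+1}\nu_{Q^k}).$$
By Lemma 4.9, $\hat z$ is within $\eta\ell_k$ of the plane of $Q^k$. Hence $y_{k+1}\in W^\pm_{Q^k}$, and
$$\delta(y_{k+1})\ge\ell_{k+1}-2\eta\ell_k\ge\ell_{k+1}/2.$$
If $k+1<m$, Lemma 4.9 for $Q^{k+1}$ now shows that $y_{k+1}\in W^+_{Q^{k+1}}\cup W^-_{Q^{k+1}}$, and the construction continues.

By Claim 4.11,
$$|L_{y_0}(z)|\le|L_{y_m}(z)|+\sum_{k<m}|L_{y_k}(z)-L_{y_{k+1}}(z)|\lesssim\ell_m+\sum_{k<m}b(Q^k)\ell_k.$$
Either $\ell_m<\delta(z)$, or $\gamma(Q^m)=1$ and $z\in B_{Q^m}$. In both cases
$$\operatorname{dist}(z,P_Q)\lesssim\delta(z)+\sum_{Q'\in\mathbf S^*,\ \ell(Q')\le\ell(Q)}\gamma(Q')\,\ell(Q')\,1_{B_{Q'}}(z).$$
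Bounded overlap within each generation and the Cauchy–Schwarz inequality yield
$$\widetilde\beta(Q)\lesssim\int_{B_Q}\frac{\delta^2}{\ell(Q)^2}\,d\sigma+\sum_{Q'\in\mathbf S^*,\ \ell(Q')\le\ell(Q)}\gamma(Q')^2\,\frac{\ell(Q')}{\ell(Q)}\,\sigma(B_Q\cap B_{Q'}).$$

Sum over the good cubes $Q\in\mathbf S$. Since $\delta\le3\ell(Q)$ on $B_Q$, the sums over generations are geometric in both terms. The total is at most a constant times
$$\sigma\big(B(x_R,5\ell(R))\big)+\sum_{Q'\in\mathbf S^*}\gamma(Q')^2\sigma(B_{Q'}).$$
By Lemmas 3.5 and 4.8, this is $\lesssim\ell(R)^{n+1}$. ∎

## 5. Carleson measure estimates: proof of Theorems 1.2 and 1.4

**Proposition 5.1.** *If $\Omega$ has capacitary corkscrews and the packing property, then the set $F\supset E$ of Lemma 3.5 is P-UR, with constants depending only on $n$, $c_0$ and $C_1$.*

*Proof.* Lemma 3.6 and Proposition 4.10 give

$$\sum_{Q\subset Q_0}\widetilde\beta(Q)\lesssim\ell(Q_0)^{n+1}\tag{5.2}$$

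when $\ell(Q_0)<\operatorname{diam}E$. The estimate extends to all $Q_0$, because each generation has boundedly many cubes with $\ell(Q)\ge\operatorname{diam}E$, and these obey the trivial bound.

Let $z\in F$ and $s>0$. If $s<c_2\delta(z)$, then $\beta_F(z,s)=0$. Otherwise assign to $(z,s)$ the smallest cube $Q\ni\hat z$ with $\ell(Q)\ge(1+c_2^{-1})s$. Then $B(z,s)\subset B_Q$ and $\beta_F(z,s)^2\lesssim\ell(Q)^{-n-1}\widetilde\beta(Q)$.

The pairs assigned to a given $Q$ have $d\sigma\,ds/s$-measure $\lesssim\ell(Q)^{n+1}$. The cubes assigned to pairs in $B(y,r)\times(0,r)$ lie in boundedly many cubes of size comparable to $r$. So (5.2) implies (2.2). ∎

*Proof of Theorem 1.2.* Chebyshev's inequality gives (b) ⇒ (c). Lemma 3.3 and Proposition 5.1 give (c) ⇒ (a).

For (a) ⇒ (b) we follow [G, Section 2]. Let $F\supset E$ be P-UR, let $\sigma=\mathcal H^{n+1}|_F$, and put $\delta_F=\operatorname{dist}(\cdot,F)$. Let $u$ be caloric in $\Omega$ with $|u|\le1$. Extended by zero, $u$ is caloric in $F^c$. Theorem 2.3 therefore controls the part of the integral in (1.1) where $\delta_F\ge\delta/4$.

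If $\delta_F(y)<\delta(y)/4$, then $\operatorname{diam}F>\delta(y)/2$, and $B(y,\delta(y)/2)$ contains a ball of radius $\delta(y)/4$ centered on $F$. Hence
$$|\nabla u(y)|^2\delta(y)\lesssim\delta(y)^{-1}\lesssim\delta(y)^{-n-2}\,\sigma\big(B(y,\delta(y)/2)\big).$$
For fixed $z$, the points $y$ with $\|y-z\|<\delta(y)/2$ satisfy $\delta(y)\approx\delta(z)$ and fill a volume $\lesssim\delta(z)^{n+2}$. By Fubini's theorem, the remaining part of the integral is $\lesssim\sigma(B(x,2r))\lesssim r^{n+1}$. ∎

*Proof of Theorem 1.4.* If $E$ is P-UR, then (1.1) holds by Theorem 1.2. Conversely, suppose that $\Omega$ has corkscrews and ADR boundary $E$, and that (1.1) holds. By Lemma 2.5 and Theorem 1.2, $E$ lies in a P-UR set $F$. Since $\mathcal H^{n+1}|_E\le\mathcal H^{n+1}|_F$, the estimate (2.2) passes from $F$ to $E$.

Finally, let $E$ be any ADR set. The $\eta r$-neighborhood of $E$ occupies a volume $\lesssim\eta r^{n+2}$ in $B(x,r)$. Thus $E^c$ satisfies the corkscrew condition, and its boundary is $E$. ∎

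## 6. Further remarks

The Carleson measure estimate entered the converse only through the packing property. This has a consequence for the Dirichlet problem.

**Corollary 6.1.** *Let $\Omega$ satisfy the corkscrew condition and have ADR boundary $E$, and let $\sigma=\mathcal H^{n+1}|_E$. Suppose that for some $C,\theta>0$,*
$$\omega^p(A)\le C\big(\sigma(A)/\delta(p)^{n+1}\big)^\theta$$
*for all Borel $A\subset E$ and all $p\in\Omega$ with $\delta(p)<\operatorname{diam}E$. Then $E$ is P-UR.*

*Proof.* The sets in Definition 3.2 satisfy $\omega^{p_Q}(A_Q)\ge\varepsilon_1$, by Lemma 3.1. Hence $\sigma(A_Q)\gtrsim\ell(Q)^{n+1}$. They are disjoint subsets of $Q_0$, so the packing property holds. Apply Proposition 5.1 and pass to the subset $E$ as above. ∎

The hypothesis holds with $\theta=1/q$ if the solutions $p\mapsto\int f\,d\omega^p$ obey a nontangential maximal estimate in $L^q(\sigma)$. Indeed, $p$ lies in the cones at all points of a surface ball of radius comparable to $\delta(p)$. So $L^q$ solvability implies parabolic uniform rectifiability without the time-symmetric regularity assumed in [BHMN2].

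The capacity requirement in Definition 2.4 cannot simply be omitted. Let $K$ be the set of nonnegative integers whose ternary digits are all 0 or 2, and let $E=\mathbb Z\times\mathbb Z^{n-1}\times K$. Then $E^c$ has corkscrews. Isolated points are removable for bounded caloric functions, so every such function in $E^c$ is constant, and (1.1) holds. But $B(0,3^k)$ contains $\gtrsim2^k3^{k(n+1)}$ points of $E$ at mutual distance at least 1. Hence $E$ lies in no ADR set.

Definition 2.4 does retain an ordering in time. It fails, for example, at the top face of a finite cylinder. We do not know whether Theorem 1.2 remains true under the corkscrew condition and an undirected lower bound on thermal capacity alone.

## Appendix A. Proof of Lemmas 3.5 and 4.6

*Proof of Lemma 3.5.* For each $Q\in\mathbb D$ choose a point of $B_Q$ at which $\delta\approx\ell(Q)$. We take $p_Q$ if $\ell(Q)<\operatorname{diam}E$, and any point at distance $2\ell(Q)$ from $x_Q$ otherwise. Let $I_Q$ be a parabolic Whitney cube of $E^c$ containing this point. Each Whitney cube is chosen a bounded number of times.

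Let $\Pi_Q$ be the intersection of the closed concentric cube $\frac12I_Q$ with the plane $\{x_n=\text{const}\}$ through its center. Let $\sigma_Q$ be Lebesgue measure on $\Pi_Q$, normalized to have mass $\ell(Q)^{n+1}$.

Fix $k$. Define a family $\mathcal A_k$ of cubes of size at least $16^{-k}$, by induction from small cubes to large ones:
$$Q\in\mathcal A_k\iff\sum_{Q'\in\mathcal A_k,\ Q'\subsetneq Q}\ell(Q')^{n+1}<\ell(Q)^{n+1}.$$
Let $M_k(Q)$ be the sum of $\ell(Q')^{n+1}$ over $Q'\in\mathcal A_k$ with $Q'\subset Q$. If $\ell(Q)\ge16^{-k}$, then $M_k(Q)\ge\ell(Q)^{n+1}$. If $Q\in\mathcal A_k$, then $M_k(Q)\le2\ell(Q)^{n+1}$. Applying (3.4) to the maximal members of $\mathcal A_k$ inside a cube, we get $M_k(Q)\lesssim\ell(Q)^{n+1}$ for every $Q$.

Put $\sigma_k=\sum_{Q\in\mathcal A_k}\sigma_Q$. We claim that $\sigma_k(B(y,r))\lesssim r^{n+1}$ for all balls. If $r\le\delta(y)/2$, the ball meets boundedly many $\Pi_Q$, and the bound is clear. Otherwise, the cubes $Q$ for which $\Pi_Q$ meets the ball lie in boundedly many cubes of size comparable to $r$, and we use the upper bound for $M_k$. The lower bound for $M_k$ gives $\sigma_k(B(x,r))\gtrsim r^{n+1}$ for $x\in E$, once $k$ is large in terms of $r$.

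Pass to a subsequence along which $\sigma_k$ converges weakly to a measure $\sigma$, and the indicator function of $\mathcal A_k$ converges pointwise to that of a family $\mathcal A$. Both bounds pass to $\sigma$. Off $E$ we have $\sigma=\sum_{Q\in\mathcal A}\sigma_Q$, and so
$$F=\operatorname{supp}\sigma=E\cup\bigcup_{Q\in\mathcal A}\Pi_Q.$$

Let $y\in\Pi_Q$ with $Q\in\mathcal A$. The lower bound for $\sigma(B(y,r))$ comes from $\sigma_Q$ if $r\le2\delta(y)$, and from $B(\hat y,r/2)$ otherwise. Finally, for small $c_2$ the ball $B(y,c_2\delta(y))$ lies in the interior of $I_Q$, where $F$ coincides with $\Pi_Q$. ∎

*Proof of Lemma 4.6.* Constants may depend on $N$. Fix $i$ and write $\varrho_i=f\varrho$ with $|f|\le1$. Let $0\le\zeta_Q\le1$ be a $1/\ell(Q)$-Lipschitz function, equal to 1 on $B(x_Q,N\ell(Q))$ and supported in $B(x_Q,2N\ell(Q))$. We may discard the cubes with $\int\zeta_Q\,d\varrho=0$. For the others, choose any admissible test functions $\phi_Q$ and put
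$$c_Q=\frac{\int\zeta_Qf\,d\varrho}{\int\zeta_Q\,d\varrho},\qquad\psi_Q=\phi_Q-\zeta_Q\,\frac{\int\phi_Q\,d\varrho}{\int\zeta_Q\,d\varrho}.$$
Then $|c_Q|\le1$ and $\int\phi_Q(f-c_Q)\,d\varrho=\int\psi_Qf\,d\varrho$. The function $\psi_Q$ is bounded, has Lipschitz constant $\lesssim1/\ell(Q)$, and has zero $\varrho$-integral.

If $\ell(Q')\le\ell(Q)$, subtract the constant $\psi_Q(x_{Q'})$ from $\psi_Q$ and use Lemma 4.5. This gives
$$\Big|\int\psi_Q\psi_{Q'}\,d\varrho\Big|\lesssim\frac{\ell(Q')}{\ell(Q)}\,\ell(Q')^{n+1},$$
and the integral vanishes unless the supports meet. Fix $Q$. Apply (3.4) to each generation of smaller cubes, and bounded overlap to each generation of larger ones. We obtain $\sum_{Q'}|\int\psi_Q\psi_{Q'}\,d\varrho|\lesssim\ell(Q)^{n+1}$.

Hence $\|\sum a_Q\psi_Q\|_{L^2(\varrho)}^2\lesssim\sum a_Q^2\ell(Q)^{n+1}$ for finite sums. By duality,
$$\sum_Q\ell(Q)^{-n-1}\Big|\int\psi_Qf\,d\varrho\Big|^2\lesssim\int f^2\,d\varrho\le\varrho(B_R)\lesssim\ell(R)^{n+1}.$$
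Take the supremum over the $\phi_Q$ and sum over $i$. ∎
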